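\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{prop}{Proposition}[subsection]
\newtheorem{theo}[prop]{Theorem}
\newtheorem*{main}{Theorem}
\newtheorem{lemm}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{vide}[prop]{}
\numberwithin{equation}{prop}

\newcommand{\A}{\mathbb{A}}
\newcommand{\G}{\mathbb{G}_m}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\D}{\mathbf{D}}
\newcommand{\Dc}{D^{\mathrm b}_{\mathrm c}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\HOM}{\underline{\mathrm{Hom}}}
\newcommand{\Spec}{\mathrm{Spec}\,}
\newcommand{\tr}{\mathrm{tr}}

\begin{document}

\title{On the six operations for overconvergent isocrystals\\ without Frobenius structure}
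\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $K$ be a complete discretely valued field of mixed characteristic, with perfect residue field $k$, which contains Dwork's element $\pi$. We construct a field extension $\kappa$ of $K$ and, for every $k$-variety $X$, a $\kappa$-linear triangulated category which receives all overconvergent isocrystals on $X$. These categories have finite-dimensional spaces of morphisms, are stable under Grothendieck's six operations, and satisfy biduality and relative duality. We assume neither a Frobenius structure nor any non-Liouville condition.
\end{abstract}

\tableofcontents

\section*{Introduction}

Let $K$ be a complete discretely valued field of characteristic $0$ whose residue field $k$ is perfect of characteristic $p$. We suppose that $K$ contains an element $\pi$ with $\pi^{p-1}=-p$. A variety is a separated $k$-scheme of finite type.

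Berthelot's arithmetic $\mathcal D$-modules \cite{Ber} were designed to place overconvergent isocrystals inside categories that have finite-dimensional cohomology and are stable under the six operations. For isocrystals with a Frobenius structure, this was achieved by Caro and by Caro and Tsuzuki \cite{Car2,CT}. One ingredient is the relative duality isomorphism, whose compatibility with Frobenius is due to Caro for closed immersions \cite{Car1} and to Abe in general \cite{Abe}. The introduction of \cite{Car1} already draws attention to the dependence of the main theorems of the subject on Frobenius. For finiteness, this dependence is not a defect of the proofs. If $\alpha\in\Z_p$ is a Liouville number, the Kummer isocrystal $t^\alpha$ on $\G$ has infinite-dimensional rigid cohomology.

Two ways of working without Frobenius are known.

{\it $1^\circ$) Restricting the isocrystals.} On curves, Christol and Mebkhout obtain finiteness under non-Liouville conditions \cite{CM}, and Caro deduces the stability of holonomicity under such conditions \cite{Car3}. In any dimension, Caro constructs the six operations for isocrystals whose monodromy is potentially unipotent \cite{Car4}.

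{\it $2^\circ$) Giving up finiteness.} Qin \cite{Qin} constructs the six operations on the large categories $\D(X)$ of all solid arithmetic $\mathcal D$-modules. These contain every overconvergent isocrystal, but they satisfy neither finiteness nor biduality.

\medskip
We keep both all the isocrystals and finiteness, and we extend the scalars. Fix a non-principal ultrafilter $\U$ on the positive integers, and set
\[
\kappa=\Big\{(a_N)\in {\textstyle\prod_N} K:\ \lim_\U|a_N|^{1/N}\le1\Big\}\Big/\Big\{(a_N):\ \lim_\U|a_N|^{1/N}<1\Big\}.
\]
This is a field, in the style of Robinson's asymptotic numbers \cite{Rob}. It underlies a non-separated solid $K$-algebra $R$ (see \ref{R}). Let $\D_R(X)$ be the category of $R$-modules in $\D(X)$. An overconvergent isocrystal $E$ on $X$ gives an object $E_R=E\otimes R$ of it. We define $\Dc(X)\subset\D_R(X)$ to be the thick subcategory generated by the direct images $f_+E_R$, where $f:Y\to X$ is any morphism of varieties and $E$ is any overconvergent isocrystal on $Y$. We use $\mathcal D$-module notation, normalised so that $f^!$ is monoidal for $\otimes$.

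\begin{main}
\begin{enumerate}
\item The functor $E\mapsto E_R$ from overconvergent isocrystals on $X$ to $\Dc(X)$ is exact and faithful, and commutes with tensor products and inverse images.
\item $\Dc(\Spec k)$ is the bounded derived category of finite-dimensional $\kappa$-vector spaces. For $\M,\NN\in\Dc(X)$, the space $\bigoplus_i\Hom(\M,\NN[i])$ has finite dimension over $\kappa$.
\item There is a duality $\DD$ on $\Dc(X)$ with $\DD\DD\simeq\mathrm{id}$. The categories $\Dc$ are stable under
\[
f_+,\quad f^!,\quad f_!=\DD f_+\DD,\quad f^+=\DD f^!\DD,\quad \DD(\DD-\otimes\,\DD-),\quad \mathcal Hom=\DD(-)\otimes-,
\]
and these six functors satisfy the usual adjunctions.
\item If $f$ is proper, then $f_+\DD\simeq\DD f_+$. If $f$ is smooth of relative dimension $d$, then $f^+\simeq f^![-2d]$. If $X$ is smooth of dimension $d$, then $\DD E_R\simeq E^\vee_R[-2d]$.
\item If $X$ is smooth and $E$ admits a Frobenius structure, then $\Hom(\one,E_R[i])=H^i_{\mathrm{rig}}(X,E)\otimes_K\kappa$.
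\end{enumerate}
\end{main}

The article has two parts. The first is analytic. We show that, after tensoring with $R$, the de Rham complex of a family of solvable connections on the affine line has finite rank over a dense open of the base. Kedlaya's monodromy theorem without Frobenius \cite{Ked4} reduces this to the Robba condition. We then average over roots of unity of $p$-power order, as Dwork does in defining exponents \cite{Dw}. A dimension count in the spirit of Bernstein's inequality shows that the resonances are too sparse to survive in infinite number over $R$.

The second part is geometric. A twist by an Artin--Schreier isocrystal of large degree, an idea close to those of Katz and Laumon \cite{KL}, reduces every direct image to the direct image of an actual isocrystal along a curve. Duals are controlled by means of determinants. Finally we pass from dense opens to the whole variety by Deligne's induction \cite{Del}, in a form inspired by Lu and Zheng \cite{LZ}. The formalism of the preprint \cite{Qin} is used throughout, by way of the statements listed in \ref{qin}.

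The construction depends on $\U$, and $E\mapsto E_R$ need not be full. For instance, let $n_{j+1}=p^{2n_j}$ and $\alpha=\sum p^{n_j}$. If $\{n_j\}\in\U$, the partial sums of $\alpha$ trivialise $t^\alpha$ over $R$. We do not construct a perverse $t$-structure on $\Dc(X)$.

\section*{Conventions}

$\bullet$ We normalise $|p|=1/p$. Limits in $N$, the symbol $o(N)$ and the words ``almost all $N$'' refer to $\U$. A sequence of reals $w_N\ge0$ is \emph{moderate} if $\lim w_N^{1/N}\le1$, and \emph{negligible} if $\lim w_N^{1/N}<1$. For vectors and operators, these words apply to the norms. A family of scalars is \emph{primitive} if its largest absolute value is $1$.

$\bullet$ Banach spaces and their inductive limits are viewed as solid $K$-modules. They are flat, and the solid tensor product of two Banach spaces is their completed tensor product \cite[\S3]{RR}.

$\bullet$ Let $S$ be a smooth connected affine variety, and $A$ its dagger algebra over $K$. By Noether normalisation, $A$ is finite locally free over some $K\langle x_1,\dots,x_n\rangle^\dagger$. Hence $A=\varinjlim_{\lambda>1}A_\lambda$, where $A_\lambda$ is finite over the polydisc of radius $\lambda\in p^{\mathbb Q}$. We give $A_\lambda$ its spectral norm $|\cdot|_\lambda$. The characteristic polynomial of $b$ shows that $\log|b|_\lambda$ is convex in $\log\lambda$. We write $L$ for the completion of $\mathrm{Frac}\,A$ for $|\cdot|_1$.

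$\bullet$ Such an $S$ is \emph{small} if it is finite \'etale over an affine space. Over any field of characteristic $p$, a smooth connected variety has a small dense open \cite{Ked2}. The variety $\G$ is small, by $y\mapsto y^p+1/y$. Finite projective modules over $K\langle x_1,\dots,x_n\rangle^\dagger$ are free \cite[\S6]{Ked1}. If $g$ is finite \'etale, then $E$ is a summand of $g^*g_*E$. So every overconvergent isocrystal on a small variety is a summand of one whose module is free.

\section{Finiteness of the de Rham complex of the relative affine line}

\subsection{Notation and statement}

\begin{vide}[The ring $R$]\label{R}
Let $V$ be a Banach space. For a positive sequence $w$, let $\ell^\infty(w,V)$ be the Banach space of sequences in $V$ with $|v_N|=O(w_N)$. Let $V^{\mathrm{mod}}$ and $V^{\mathrm{neg}}$ be the colimits of these solid modules over moderate and negligible $w$ respectively. We put $R=K^{\mathrm{mod}}/K^{\mathrm{neg}}$. This is a solid $K$-algebra with underlying field $\kappa$.

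Replacing $w_N$ by $Nw_N$ shows that one may use $c_0$ in place of $\ell^\infty$. Hence
\[
V_R:=V\otimes^{\mathbb L}_KR=V^{\mathrm{mod}}/V^{\mathrm{neg}}.
\]
A moderate sequence of operators $V\to V'$ therefore defines a map $V_R\to V'_R$. This map is zero exactly when the sequence is negligible. We usually omit the index $N$.
\end{vide}

\begin{vide}[Modules of finite rank]\label{rank}
Let $(n_N)$ be a sequence of integers. The projections of $c_0(K)$ onto its first $n_N$ coordinates define a summand $A_R^{(n)}$ of $c_0(K)\otimes A_R$. It is a self-dual $A_R$-module, since the tensors that represent the identity matrices have norm $1$. Its endomorphisms are thus the moderate sequences of $n_N\times n_N$ matrices over some $A_\lambda$, modulo the negligible ones. By Newton's method, an idempotent endomorphism is represented by idempotent matrices.

An $A_R$-module is \emph{of finite rank} if it is the image of such an idempotent, with matrices of a rank $r$ independent of $N$. Such modules are dualizable. They are stable under summands, tensor products, extension of scalars, and finite locally free restriction of scalars. Their exterior powers are computed term by term. If $A=K$, an orthonormal basis of the image shows that the module is $R^r$.
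\end{vide}

\begin{vide}[Hypotheses]\label{hyp}
Let $M$ be a free $A\langle t\rangle^\dagger$-module with basis $v_1,\dots,v_r$. Let $\nabla$ be an $A$-linear connection on $M$ for $d/dt$, and write $\nabla^{[j]}=\nabla^j/j!$.

Let $\varphi\in A[u^{\pm1}]$ be a monic Laurent polynomial of degree $\nu\ge1$ with integral coefficients. We assume that the reduction of $\varphi'$ is non-zero and that its leading coefficient is a unit on $S$. Then, for $\sigma>1$ close to $1$ and $\lambda$ close enough to $1$, the map $t=\varphi(u)$ is a finite \'etale cover of the circle $|t|=\sigma^\nu$ by the circle $|u|=\sigma$, over $A_\lambda$. Let $\theta=u\varphi'\nabla$ be the action of $u\,d/du$ on $\varphi^*M$.

Until the end of \S\ref{result} we assume that \emph{$\varphi^*M$ satisfies the Robba condition over $L$ on an annulus $1<|u|<\sigma_0$}. This means that its generic radius of convergence on each circle $|u|=\sigma$ equals $\sigma$. We take $\sigma_0$ close to $1$.
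\end{vide}

\begin{theo}\label{line}
Under these hypotheses, $\nabla:(tM)_R\to M_R$ is injective and its cokernel is of finite rank.
\end{theo}

{\bf Summary of the chapter.} We invert $\theta$ outside the part fixed by the $p^m$-th roots of unity, where $p^m$ is close to $N$. This requires the Robba condition over some $A_\lambda$, and not only over $L$ (\ref{over}). It also requires that the projector onto the fixed part improve the radius of convergence (\ref{sparse}). Both facts follow from Lemma \ref{count}.

\subsection{First part of the proof: a dimension count}

\begin{vide}\label{calc}
We put $|\sum b_{ij}u^jv_i|_{\lambda,\sigma}=\max|b_{ij}|_\lambda\sigma^j$. The logarithm of this norm is convex in $(\log\lambda,\log\sigma)$.

Let $q=p^m$. Let $\C_m$ be the algebra of functions $f(x)$ on $\Z_p$ that are given on each class $a+q\Z_p$ by an element of $K\langle z\rangle$, where $z=(x-a)/q$. Let $|f|_m$ be the maximum of the Gauss norms. The polynomials $\lfloor j/q\rfloor!\binom xj$ form an orthonormal basis of $\C_m$ \cite{Am}. We write $\chi_a\in\C_m$ for the indicator function of $a+q\Z_p$.

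We have $f(\theta)u^j=u^jf(\theta+j)$, and $|\cdot|_m$ is invariant under translation. So if $|f(\theta)v_i|_{\lambda,\sigma}\le C|f|_m$ for all $i$ and all polynomials $f$, then $\C_m$ acts on the sections over the circle, and $f(\theta)$ has operator norm at most $C|f|_m$.

By the bounds of Dwork and Robba \cite{DR}, the Robba condition gives $|\binom\theta jv_i|_{1,\sigma}=O(j^{r-1})$, locally uniformly in $\sigma$. Therefore, for large $m$,
\begin{equation}\label{DR}
|f(\theta)|_{1,\sigma}\le p^{rm}|f|_m .
\end{equation}

Fix $\sigma$, and $c>0$ with $[\sigma e^{-c},\sigma e^c]\subset(1,\sigma_0)$. To estimate $|\cdot|_{1,\sigma}$, we may extend $L$ to a complete algebraically closed field $\Omega$ and rescale $u$ so that $\sigma$ becomes $1$. We then write $|\cdot|$ for this norm. Applying \eqref{DR} on the two boundary circles gives, for $|f|_m\le1$,
\begin{equation}\label{decay}
\big|\text{coefficient of }u^j\text{ in }f(\theta)v_i\big|\le q^re^{-c|j|}.
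\end{equation}
\end{vide}

\begin{lemm}\label{count}
Let $d=4r$ and let $m$ be large. Let $w_0,\dots,w_d$ be vectors of the form $u^jf(\theta)v_i$, with $0\le j\le q$ and $|f|_m\le1$, which are all fixed by the same $\chi_a(\theta)$. Then there is a primitive family $(b_l)$ in $\Omega$ with $|\sum b_lw_l|\le q^{2r}e^{-cq}$.
\end{lemm}

\begin{proof}
Consider the $(4r+1)q$ vectors $u^sw_l$ with $0\le s<q$. Each has $4rq$ coordinates in degrees $[-q,3q)$. By \eqref{decay}, its other coordinates are bounded by $q^re^{-cq}$. So some primitive combination $\sum b_{sl}u^sw_l$ has norm at most $q^re^{-cq}$. Choose $s$ such that $(b_{sl})_l$ is primitive, and apply $\chi_{a+s}(\theta)$. This operator has norm at most $q^r$, and it extracts $u^s\sum_lb_{sl}w_l$.
\end{proof}

\begin{lemm}\label{Q}
There is $c_1>0$ such that, for large $m$, some $Q_m\in\C_m$ has the following properties. On each class modulo $q$ it is a product of at most $dr$ factors $z-\alpha$ with $\alpha\in\Z_p$. For all $i$ it satisfies $|Q_m(\theta)v_i|_{1,\sigma}\le e^{-c_1q}$.
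\end{lemm}

\begin{proof}
Fix $a$ and $i$. Lemma \ref{count}, applied to the vectors $(z^l\chi_a)(\theta)v_i$, gives a primitive $P\in\Omega[z]$ of degree at most $d$ with $|(P\chi_a)(\theta)v_i|\le\xi$, where $\xi=q^{2r}e^{-cq}$. We treat the primitive linear factors $\ell$ of $P$ one at a time. Put $\tau=\min_{\Z_p}|\ell|$.

If $\tau\ge\xi^{1/(r+2)}$, we remove $\ell$. The function $\chi_a/\ell$ has norm $1/\tau$ in $\C_{m+n}\widehat\otimes\Omega$, for some $n$ with $p^n\le p/\tau$. By \eqref{DR}, the bound becomes $(pq)^r\tau^{-r-1}\xi$.

Otherwise $\ell$ lies, up to a unit, within $\tau$ of some $z-\alpha$ with $\alpha\in\Z_p$. We replace $\ell$ by $z-\alpha$, and the bound becomes $\max(\xi,q^r\tau)$.

In both cases we may continue with $(pq)^r\xi^{1/(r+2)}$ in place of $\xi$. After at most $d$ steps, the bound is still exponentially small in $q$. On the class of $a$, we define $Q_m$ as the product over $i$ of the resulting polynomials.
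\end{proof}

\subsection{Second part of the proof: overconvergence of the Robba condition}

\begin{prop}\label{over}
For each $\sigma\in(1,\sigma_0)$ there are $\lambda>1$ and $C$ such that $|f(\theta)|_{\lambda,\sigma}\le C^m|f|_m$ for all large $m$ and all $f\in\C_m$.
\end{prop}

\begin{proof}
Put $D=dr$ and take $m_0$ large. For a fixed $\lambda$ near $1$, the norms $|\binom\theta jv_i|_{\lambda,\sigma}$ grow at most exponentially in $j$. For $\lambda=1$, the norms of $\lfloor j/p^{m_0}\rfloor!\binom\theta jv_i$ are at most $p^{rm_0}$ and decay exponentially. By convexity there is $\lambda_{m_0}>1$ for which the latter norms are all at most $p^{(r+1)m_0}$.

For $m\ge m_0$, define
\[
\log\lambda_{m+1}=(1-m^{-2})\log\lambda_m,\qquad C_m=p^{(r+1)m_0+D(m-m_0)}.
\]
The $\lambda_m$ decrease to a limit greater than $1$. So it suffices to prove, by induction on $m$, that $|f(\theta)|_{\lambda_m,\sigma}\le C_m|f|_m$.

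Assume this for $m$. Lemma \ref{Q} and convexity give
\begin{equation}\label{small}
|Q_m(\theta)v_i|_{\lambda_{m+1},\sigma}\le C_me^{-c_1p^m/m^2}\le p^{-D-1}.
\end{equation}
The last inequality holds because $C_m\le p^{(D+r+1)m}$ and $m_0$ is large.

Let $f\in\C_m$. On each class, divide successively by the factors of $Q_m$ to write $f=f_0+Q_mf_1$. The map $f\mapsto(f-f(\alpha))/(z-\alpha)$ has norm at most $1$ for $|\cdot|_m$, and at most $p$ for $|\cdot|_{m+1}$. Hence
\[
|f_0|_m\le p^D|f|_{m+1},\qquad |f_1|_{m+1}\le p^D|f|_{m+1},\qquad |f_1|_m\le|f|_m .
\]
In the norm $|\cdot|_{\lambda_{m+1},\sigma}$, we deduce from \eqref{small} that
\[
|f(\theta)v_i|\le\max\Big(C_mp^D|f|_{m+1},\ p^{-D-1}\sup_{j,i'}|f_1(\theta+j)v_{i'}|\Big).
\]
Apply the same inequality to the translates of $f_1$, and iterate. The first term does not increase. After $n$ steps, the second is at most $p^{-n(D+1)}C_m|f|_m$, which tends to $0$. Thus $|f(\theta)v_i|\le C_{m+1}|f|_{m+1}$ for all $f\in\C_m$, and in particular for all polynomials. By \ref{calc}, this is the assertion for $m+1$.
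\end{proof}

\subsection{Third part of the proof: sparsity of the resonances}

From now on, $q=p^m$ is the least power of $p$ with $q\ge N$. By \ref{over}, if $f\in\C_m$ is a moderate sequence, then $f(\theta)$ is a moderate sequence of operators. On a closed interval of radii, a single $\lambda$ will do, by convexity.

\begin{prop}\label{sparse}
Let $\sigma\in(1,\sigma_0)$. There are $\lambda>1$, a neighbourhood $J$ of $\sigma$, constants $c_2,\varepsilon>0$ and a sequence $\delta=o(N)$ such that, for almost all $N$,
\[
|\chi_{-j}(\theta)v_i|_{\lambda,\sigma'}\le e^{-c_2j}\qquad(\sigma'\in J,\ \ \delta\le j\le\varepsilon N,\ \ 1\le i\le r).
\]
\end{prop}

\begin{proof}
We first work with the norm $|\cdot|$ of \ref{calc}. Call an integer $j\in[\sqrt N,N]$ \emph{resonant} if $|\chi_{-j}(\theta)v_i|>e^{-cj/10}$ for some $i$. We claim that, for large $N$, there are no resonant integers $j_0,\dots,j_d$ with $j_{l+1}\ge4j_l$.

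Suppose there are, and let $w_l=u^{j_l}\chi_{-j_l}(\theta)v_{i_l}$ be the corresponding vectors. They are all fixed by $\chi_0(\theta)$. By \eqref{decay}, $w_l$ attains its norm in a degree $n_l$ with $|n_l-j_l|\le j_l/5$. For $l'\ne l$ we have $|n_l-j_{l'}|\ge j_{l'}/2$. So the coefficient of $w_{l'}$ in degree $n_l$ has norm at most $q^re^{-cj_{l'}/2}<|w_{l'}|$. It follows that the $w_l$ are orthogonal. Every primitive combination of them thus has norm greater than $e^{-cq/10}$, which contradicts \ref{count}.

The resonant integers therefore lie in at most $d$ intervals $[a_l,4a_l)$. Along $\U$, each ratio $a_l/N$ has a limit, which is either zero or positive. So there are $\varepsilon>0$ and $\delta=o(N)$, with $\delta\ge\sqrt N$, such that $[\delta,\varepsilon N]$ contains no resonant integer.

Finally, by \ref{over}, the norms of $\chi_{-j}(\theta)v_i$ at $(\lambda,\sigma e^{\pm c})$ are bounded by a power of $N$, for some $\lambda>1$. Convexity gives the statement for $\sqrt\lambda$, $J=[\sigma e^{-c/2},\sigma e^{c/2}]$ and $c_2=c/30$.
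\end{proof}

\subsection{Conclusion of the proof}\label{result}

For a given $\lambda$, let $X_\rho$ and $H_\rho$ be the Banach $A_\lambda$-modules of sections of $M$ over the disc $|t|\le\rho$ and over the circle $|t|=\rho$. Put $X^\dagger_\rho=\varinjlim_{\rho'>\rho}X_{\rho'}$.

\begin{lemm}\label{para}
Each point of $(1,\sigma_0^\nu)$ has a neighbourhood $[\rho_-,\rho_+]$ with the following property, for $\lambda$ close enough to $1$. There are moderate operators $P:X_\rho\to tX_\rho$, compatible as $\rho$ varies in $[\rho_-,\rho_+]$, and moderate operators $K_0,K_1:X_{\rho_-}\to X_{\rho_+}$, such that
\[
P\nabla=1-K_0,\qquad \nabla P=1-K_1\qquad\text{on }(X^\dagger_\rho)_R\quad(\rho_-\le\rho<\rho_+).
\]
\end{lemm}

\begin{proof}
Take $\rho_\pm=\sigma_\pm^\nu$, where $[\sigma_-,\sigma_+]\subset J$ and $\sigma_+\le e^{c_2}\sigma_-$. Let $\mu$ be the truncation to degrees at most $\varepsilon N$ in $u$. The operator $1-\mu$ is negligible as a map from any circle to a smaller one. Since $\chi_0(\theta)u^jv_i=u^j\chi_{-j}(\theta)v_i$, Propositions \ref{over} and \ref{sparse} show that $\chi_0(\theta)\mu$ is moderate from the circle of radius $\sigma_-$ to every circle of radius in $[\sigma_-,\sigma_+]$. Indeed, the degrees $j<\delta$ cost at most a power of $N$ times $e^{c_2\delta}$, and the degrees $\delta\le j\le\varepsilon N$ cost nothing.

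The function $g=(1-\chi_0)/x$ lies in $\C_m$ and has norm at most $q$. Put $w=u\varphi'$, and let $\tr$ be the trace of $\varphi$ divided by $\nu$. Then $G=\tr\circ g(\theta)\circ w$ is moderate on each $H_\rho$, and
\[
G\nabla=1-\tr\circ\chi_0(\theta),\qquad \nabla G=1-\tr\circ w^{-1}\chi_0(\theta)w .
\]
Let $\Pi$ be the projection onto the positive powers of $t$, and put $P=\Pi G$. The commutator $\nabla\Pi-\Pi\nabla=(1-\Pi)\nabla\Pi-\Pi\nabla(1-\Pi)$ is bounded from $H_{\rho_-}$ to $X_{\rho_+}$. On $X_{\rho_-}$, the operator $1-\Pi$ takes the constant term. On $(X_\rho^\dagger)_R$ we may replace $\chi_0(\theta)$ by $\chi_0(\theta)\mu$. The lemma therefore holds with
\[
K_0=1-\Pi+\Pi\,\tr\,\chi_0(\theta)\mu,\qquad
K_1=1-\Pi+\Pi\,\tr\,w^{-1}\chi_0(\theta)\mu w-(\nabla\Pi-\Pi\nabla)G.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{line}]
Let $C_\rho$ be the complex $\nabla:(tX^\dagger_\rho)_R\to(X^\dagger_\rho)_R$.

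1) \emph{Independence of the radius.} Let $\rho_-\le\rho'<\rho<\rho_+$. The $K_i$ act by zero on the kernel and on the cokernel of $(X^\dagger_\rho)_R\to(X^\dagger_{\rho'})_R$, so $\nabla$ is invertible on both. Since $X^\dagger_\rho/tX^\dagger_\rho$ does not depend on $\rho$, the map $C_\rho\to C_{\rho'}$ is a quasi-isomorphism. Thus all transition maps between the complexes $C_\rho\otimes_{A_\lambda}A$, for $1<\rho<\sigma_0^\nu$, are quasi-isomorphisms. Their colimit is the complex of the theorem. It is therefore enough to treat a single $C_\rho$. We fix $\rho_-<\rho<\rho_2<\rho_+$.

2) \emph{Splitting.} Let $\tau$ be the truncation to degrees at most $h$ in $t$. Choose $h=o(N)$ so large that $K_0(1-\tau)$ and $(1-\tau)K_1$ have norm at most $1/2$ on $X_{\rho'}$ for all $\rho'\in[\rho,\rho_2]$. Then $U_0=1-K_0(1-\tau)$ and $U_1=1-(1-\tau)K_1$ have inverses of norm $1$, and
\[
U_0^{-1}P\nabla=1-U_0^{-1}K_0\tau,\qquad \nabla PU_1^{-1}=1-\tau K_1U_1^{-1}.
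\]
Solving $\nabla x=y$ coefficient by coefficient shows that $\tau=T\nabla$ on $tX^\dagger_\rho$, with $|T|\le C^h$. Thus $T$ is moderate, and by the first identity $\nabla$ has a left inverse on $(tX_\rho^\dagger)_R$. By the second identity, the identity map of its cokernel $V$ factors through the image of $\tau$. So $V$ is the image of a sequence of idempotent matrices as in \ref{rank}. It remains to bound their ranks.

3) \emph{The rank.} Specialise at a classical point of $A_\lambda$, and suppose that the ranks are at least $l+r$ for almost all $N$. We then find polynomial sections $w_1,\dots,w_l$ of degree at most $h$, and linear forms $\psi_1,\dots,\psi_l$ on $X_{\rho_2}$, all moderate, such that $\psi_i(w_{i'})-\delta_{ii'}$ and $\psi_i\circ\nabla$ are negligible. Here $r$ dimensions have been spent on killing the $\nabla v_i$.

Choose $H=o(N)$, tending to infinity, such that the $w_i$ and the $\psi_i$ have norms at most $e^H$, on $X_{\rho_+}$ and $X_{\rho_2}$ respectively. For $0\le j<H$, put
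\[
T_j=\sum_{n=j}^{H-1}(-1)^n\binom nj\nabla^{[n]}\circ(-t)^{n-j}.
\]
Modulo operators of the form $\nabla\circ B$, we have $t^s\nabla^{[n]}\equiv(-1)^n\binom snt^{s-n}$. Hence, for $0\le s<H$,
\[
t^sT_j\equiv t^{s-j}\sum_n(-1)^{n-j}\binom sn\binom nj=\delta_{sj}.
\]
The operators $T_j$, and the operators $B$ that occur, have norms at most $C^H$, where $C$ does not depend on $l$. So the square matrix $\big(\psi_i(t^sT_jw_{i'})\big)$, of size $lH$, differs from the identity by a negligible matrix.

Now truncate each $T_jw_{i'}$ to degrees less than $C'H$. This changes the entries by at most $(e^2C\rho_2)^H(\rho_2/\rho_+)^{C'H}$, which is less than $1$ for an integer $C'$ independent of $l$. The matrix remains invertible, and it factors through a space of dimension $rC'H$. So $l\le rC'$. The ranks are bounded, and hence constant for almost all $N$.
\end{proof}

\subsection{The case of a twist of large degree}

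\begin{prop}\label{twist}
Let $(M,\nabla)$ be a free $A\langle t\rangle^\dagger$-module coming from an overconvergent isocrystal on $\A^1_S$. Let $a\in A$ be an integral lift of a unit on $S$. For every large integer $D$ prime to $p$, the operator $\nabla_a=\nabla+\pi aDt^{D-1}$ is injective on $M$, and its solid cokernel is a finite projective $A$-module.
\end{prop}

\begin{proof}
By overconvergence, for each $\eta>1$ the norms of $\nabla^{[n]}$ on $X_1$ are $O(\eta^n)$, for $\lambda$ close to $1$. On some fixed $X_{\rho_0}$ they are $O(\rho_0^{\beta n})$. By convexity they are $O(\eta^n\rho^{\beta n})$ on $X_\rho$, for $1\le\rho\le\rho_0$. Take $D>\beta+3$.

Let $1<\rho'<\rho\le\rho_0$. Take $\eta=\rho'$, and choose $\lambda$ such that also $|a^{-1}|_\lambda\le\rho'$. For $n$ a power of $p$, let $c^\pm\in A[t]$ be the coefficient of $Z^n$ in $\exp(\pm\pi a((t+Z)^D-t^D))$. Then $\nabla^{[n]}-c^-$ has $\nabla_a$ as a right factor, and $(-1)^n\nabla^{[n]}-c^+$ has $\nabla_a$ as a left factor.

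The terms of $c^\pm$ are integer multiples of $(\pi a)^jt^{jD-n}/j!$ with $1\le j\le n$. We have $|\pi^j/j!|\le|\pi|$, with equality for $j=n$. So the leading term $(\pm\pi aD)^nt^{(D-1)n}/n!$ is dominant at both radii $\rho$ and $\rho'$. At each of them, the quotient in the Weierstrass division by $c^\pm$ is an operator whose norm is $O(\rho^{-(D-2)n})$, respectively $O(\rho'^{-(D-2)n})$. For large $n$, the operator $\nabla^{[n]}$ is therefore a small perturbation. It follows that our two operators are injective on $X_\rho$ and on $X_{\rho'}$, and that the sections of degree less than $(D-1)n$ form a topological complement to their images.

Consequently $\nabla_a$ is a split injection on $X_\rho$ with finitely generated cokernel. Moreover both operators are invertible on $X_{\rho'}/X_\rho$, and so $\nabla_a$ is too. We conclude by passing to the colimit in $\lambda$ and $\rho'$.
\end{proof}

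\section{The six operations}

\subsection{Notation and reminders}

\begin{vide}\label{qin}
Let $\D(X)$ be the presentable stable symmetric monoidal category of sheaves on the arithmetic de Rham stack of $X$ over $K$. We write $f^!$ for its monoidal pull-back and $f_+$ for its direct image with supports. These are the functors denoted $f^*$ and $f_!$ in \cite{Qin}. We use the following results of that paper.
\begin{enumerate}
\item[(a)] $\D(\Spec k)$ is the derived category of solid $K$-modules. The functors $f_+$ and $f^!$ preserve colimits, and satisfy base change and the projection formula.
\item[(b)] If $f$ is proper, $f_+$ is left adjoint to $f^!$. If $f$ is smooth of relative dimension $d$, $f_+[-2d]$ is right adjoint to $f^!$. For complementary closed and open immersions $i$ and $j$, there is a localisation triangle $i_+i^!\to\mathrm{id}\to j_+j^!$. By $h$-descent, a universal homeomorphism induces an equivalence.
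\item[(c)] $\D(X)$ is the category of solid overconvergent crystals, and the right adjoint of $f^!$ is their direct image. In particular, for $S$ smooth affine, the value functor $\M\mapsto\M(A)$ is monoidal and conservative, and it detects dualizability. The crystals with finite projective value are the overconvergent isocrystals. Direct images are given by restriction of scalars for a finite \'etale map, and by the relative de Rham complex for $\A^n_S\to S$.
\item[(d)] $\D(\A^n)$ is the category of solid modules over the weakly complete Weyl algebra $W_n=K\langle x_i,\partial_i^{[j]}\rangle^\dagger$.
\end{enumerate}
These properties pass to the categories $\D_R(X)$ of $R$-modules. By (a), the subcategories $\Dc$ are stable under $f_+$, $f^!$ and $\otimes$.
\end{vide}

\begin{vide}\label{bundle}
Let $S$ be smooth, connected and affine. A \emph{bundle} on $S$ is an object of $\Dc(S)$ whose value is a module of finite rank, placed in degree $0$. Bundles are dualizable. We say that $\M\in\Dc(S)$ is \emph{generically smooth} if, over some dense affine open, it lies in the thick subcategory generated by bundles.

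Let $g:S'\to S$ be a finite surjective morphism of such varieties, and let $V\in\Dc(S)$. \emph{If $g^!V$ is a bundle, so is $V$.} Indeed, a lift $A\to A'$ of $g$ is finite locally free and is split by the trace. So $V(A)$ is a summand of $V(A)\otimes_AA'$. If $g$ is also radicial, then $g_+$ is inverse to $g^!$ and thus preserves bundles. Generic smoothness can therefore be checked after a finite purely inseparable extension of $k(S)$.
\end{vide}

\subsection{Generic smoothness}

\begin{lemm}\label{curve}
Let $f:\A^1_S\to S$ be the projection and $E$ an overconvergent isocrystal on $\A^1_S$. Then $f_+E_R$ is generically smooth.
\end{lemm}

\begin{proof}
We may suppose that $S$ is small and that the module $M$ of $E$ is free. Over the Robba ring of $L$ at $t=\infty$, the module $M$ is solvable. Kedlaya's theorem \cite[\S3.8]{Ked4} states that a solvable module satisfies the Robba condition after a finite extension of the constants and a finite \'etale extension of the integral Robba ring. It requires no Frobenius structure and no condition on exponents.

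By the henselian property, such an \'etale extension is determined by its residual extension. Over an algebraic closure of $k(S)$, the latter is given by $t=\overline\varphi(u)$, where $1/u$ is a uniformiser and $\overline\varphi'\ne0$. After changing $u$, we may suppose that $\overline\varphi$ is a monic Laurent polynomial. It is defined over a finite extension of $k(S)$. The Robba condition is insensitive to extension of the constants. So, after shrinking $S$, there is a finite surjection $S'\to S$ over which the hypotheses of \ref{hyp} hold.

Let $V\in\Dc(S)$ be the cone of the restriction map $f_+E_R[-2]\to0^!E_R$. Its value is the cone of $\nabla:(tM)_R\to M_R$. By Theorem \ref{line} it becomes a bundle over $S'$. By \ref{bundle} it is a bundle.
\end{proof}

\begin{prop}\label{generic}
Every object of $\Dc(S)$ is generically smooth.
\end{prop}

\begin{proof}
We treat $f_+E_R$, for $f:Y\to S$, by induction on the dimension $n$ of the generic fibre. The case of an empty generic fibre is trivial.

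After a purely inseparable extension of $k(S)$, the reduced generic fibre is generically smooth. Each of its components then has a dense open that is finite \'etale over an affine space \cite{Ked2}. We spread these maps out over a dense open of $S$. By localisation, induction, and direct image under finite \'etale maps, we reduce to $Y=\A^n_S$ with $S$ small. The case $n=0$ is clear, and the case $n=1$ is Lemma \ref{curve}. Suppose that $n\ge2$.

For a function $a$, let $\LL(a)$ be the Dwork isocrystal with connection $d+\pi\,da$. Let $y$ be the coordinate on another affine line. We choose integers $D_1,\dots,D_n$ successively. By \ref{twist}, for suitable $D_1$, the direct image of $E\otimes\LL(yx_1^{D_1})$ along $x_1$ is a shifted overconvergent isocrystal over $y\ne0$. The proposition applies because the base is small, so that $E$ is a summand of an isocrystal with free module. We twist the result by $\LL(yx_2^{D_2})$, take the direct image along $x_2$, and continue.

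Put $g=\sum x_i^{D_i}$, and let $\NN$ be the direct image of $E\otimes\LL(yg)$ on the $y$-line over $S$. By the projection formula, $\NN$ restricts to a shifted overconvergent isocrystal on $\G\times S$. Let $b:\A^1_S\to S$ and $b':\G\times S\to S$ be the projections. Since $0^!\NN=f_+E$, localisation gives a triangle
\[
f_+E\longrightarrow b_+\NN\longrightarrow b'_+(\NN|_{\G\times S}).
\]

The direct image of $\LL(yz)$ along $y$ vanishes over $z\ne0$, where $\partial_y+\pi z$ has the inverse $\sum_j(-\partial_y)^j/(\pi z)^{j+1}$. Its fibre at $z=0$ is $K[2]$. Hence $b_+\NN$ is, up to a shift, the direct image of the restriction of $E$ to the hypersurface $g=0$.

The last two terms of the triangle are thus direct images of overconvergent isocrystals, in relative dimensions $n-1$ and $1$. We tensor with $R$ and apply the induction hypothesis.
\end{proof}

\subsection{The dual of a bundle}

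\begin{lemm}\label{torsion}
A bundle $V$ of rank one on $\A^n$ has a trivial positive tensor power.
\end{lemm}

\begin{proof}
Represent the value of $V$ by a moderate sequence of idempotents of rank one over a polydisc algebra $A_\lambda$. Over a fixed finite extension of $K$, this algebra is a Tate algebra and has trivial Picard group. So, after replacing $V$ by a tensor power, we may suppose that the images of the idempotents are free. Each idempotent is then the product of a column and a row. The Gauss norm is multiplicative, so both can be scaled to be moderate. Thus $V(A)$ is free over $A_R$, with a basis $v$.

Write $\partial_iv=\omega_iv$, where $\omega_i$ is a moderate sequence. The powers $\partial_i^j$ tend to $0$ in $W_n$, so $(\partial_i^jv)_j$ is a null sequence in the solid module $A_R$. Such a sequence lifts to a null sequence $(g_j)$ in some $\ell^\infty(w,A_\lambda)$ with $w$ moderate. The relations between the $\partial_i^jv$ are identities of null sequences. So, after decreasing $\lambda$, the terms $g_0-1$ and $g_{j+1}-\partial_ig_j-\omega_ig_j$ are negligible uniformly in $j$.

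Fix $N$ for which all these terms have norm less than $1$. If we had $|\omega_i|_\lambda>1$, induction would give $|g_j|_\lambda=|\omega_i|_\lambda^j$, which is unbounded in $j$. Hence $|\omega_i|_\lambda\le1$ for almost all $N$.

The form $\omega=\sum\omega_i\,dx_i$ is closed up to a negligible error. The Poincar\'e homotopy is bounded from one polydisc to a smaller one. It gives a \emph{bounded} sequence $h$ such that $\omega-dh$ is negligible. For a large fixed integer $s$, the element $\exp(-p^sh)\,v^{\otimes p^s}$ is therefore a horizontal basis of $V^{\otimes p^s}(A)$. By \ref{qin}(c), it defines an isomorphism $\one\to V^{\otimes p^s}$.
\end{proof}

\begin{prop}\label{dual}
If $V$ is a bundle on a small variety $S$, its monoidal dual $V^\vee$ lies in $\Dc(S)$.
\end{prop}

\begin{proof}
Let $g:S\to\A^n$ be finite \'etale. Then $g_+V$ is a bundle, and $V$ is a summand of $g^!g_+V$. So we may take $S=\A^n$. Let $r\ge1$ be the rank of $V$. The canonical map $\Lambda^{r-1}V\to V^\vee\otimes\Lambda^rV$ is an isomorphism, since on values it is one term by term, with inverse given by contraction. By \ref{torsion}, the inverse of $\Lambda^rV$ is a tensor power of $\Lambda^rV$. So $V^\vee$ is a summand of a tensor power of $V$.
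\end{proof}

\subsection{Construction of the dual functor and biduality}

\begin{vide}\label{coh}
The external product $\D(X)\otimes_{\D(\Spec k)}\D(Y)\to\D(X\times Y)$ is an equivalence. For affine spaces this follows from \ref{qin}(d), since $W_n\otimes W_m=W_{n+m}$. For affine varieties it follows because $i_+$ and $i^!$ make their categories retracts of those of affine spaces. The general case follows by Mayer--Vietoris, that is, by descent for finitely many idempotent algebras $j_+\one$, which holds in every module category.

Let $\Gamma$ denote the direct image to the point, and put $\D_R=\D_R(\Spec k)$. By the preceding equivalence and base change, $\D_R(X)$ is a self-dual $\D_R$-module. The pairing is $\Gamma(-\otimes-)$ and the copairing is $\Delta_+\one$. Call a functor \emph{linear} if it preserves colimits and commutes with the action of $\D_R$. Then every linear functor $\D_R(X)\to\D_R$ is uniquely of the form $\Gamma(\mathcal P\otimes-)$.

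Let $\HOM(\M,-):\D_R(X)\to\D_R$ be the right adjoint of $\M\otimes-$. We call $\M$ \emph{coherent} if this functor is linear. In that case $\DD\M$ is defined by
\begin{equation}\label{defD}
\HOM(\M,\NN)\simeq\Gamma(\DD\M\otimes\NN).
\end{equation}
Transposing this adjunction under the self-duality shows that $\Gamma(\M\otimes-)$ is right adjoint to $\DD\M\otimes-$. So $\DD\M$ is coherent and $\DD\DD\M\simeq\M$.

If $j$ is an open immersion and $f$ is proper, then \ref{qin}(a) and (b) show that $j^!\M$ and $f_+\M$ are coherent, and that
\begin{equation}\label{comm}
\DD j^!\M\simeq j^!\DD\M,\qquad \DD f_+\M\simeq f_+\DD\M .
\end{equation}
\end{vide}

\begin{vide}\label{good}
We call $\M\in\Dc(X)$ \emph{good} if it is coherent and $\DD\M\in\Dc(X)$. The good objects form a thick subcategory. Goodness is local on $X$: apply Mayer--Vietoris first to the second variable of $\HOM$, and then to $\DD\M$.

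Let $V$ be a dualizable object on a smooth variety of dimension $d$. By \ref{qin}(b), we have $\HOM(V,\NN)=\Gamma(V^\vee\otimes\NN)[-2d]$. So $V$ is coherent and $\DD V=V^\vee[-2d]$. By \ref{generic} and \ref{dual}, it follows that \emph{on an integral variety $S$, every object of $\Dc(S)$ is good over some dense open.}
\end{vide}

\begin{lemm}\label{glue}
Let $f:X\to S$ be proper. Let $i:Z\to X$ be a closed immersion with open complement $j$, and suppose that the diagonal of $Z\times_SZ$ is an open subset. Let $\M\in\Dc(X)$. If $j^!\M$ and $f_+\M$ are good, then $\M$ is good.
\end{lemm}

\begin{proof}
Put $g=fi$. By base change and the hypothesis on the diagonal, the identity functor of $\D_R(Z)$ is a retract of $g^!g_+$.

Let $\Phi=\HOM(\M,-)$. The functors $\Phi j_+=\HOM(j^!\M,-)$ and $\Phi f^!=\HOM(f_+\M,-)$ are linear. By the triangle $i_+g^!\to f^!\to j_+j^!f^!$, so is $\Phi i_+g^!$. Hence $\Phi i_+$ is linear, being a retract of $\Phi i_+g^!g_+$. By localisation, $\Phi$ is linear, so $\M$ is coherent.

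By \eqref{comm}, both $j^!\DD\M$ and $f_+\DD\M$ lie in $\Dc$. By localisation, so does $g_+i^!\DD\M$. So does $i^!\DD\M$, which is a retract of $g^!g_+i^!\DD\M$. One more localisation gives $\DD\M\in\Dc(X)$.
\end{proof}

\begin{theo}\label{allgood}
For every variety $X$, every object of $\Dc(X)$ is good.
\end{theo}

\begin{proof}
We prove a relative statement, which gives the theorem for $S=\Spec k$. \emph{Let $f:X\to S$ be a morphism with $S$ integral, and let $\M\in\Dc(X)$. Then $\M$ is good over the inverse image of a dense open of $S$.} We use induction on the dimension $n$ of the generic fibre. The case of an empty generic fibre is trivial.

Choose a dense open immersion of $X$ into a variety proper over $S$, and replace $\M$ by its direct image. We may thus suppose that $f$ is proper. Cover $X$ by finitely many affine opens $X'$, and choose finitely many generators $x$ of each algebra $\mathcal O(X')$. The generic fibre of $(x,f):X'\to\A^1_S$ has dimension less than $n$. So $\M$ is good over the inverse image of a dense open of $\A^1_S$.

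By locality, $\M$ is good on the union of all these inverse images. Let $Z$ be its complement. On the generic fibre of $Z\cap X'$, each generator $x$ takes its values in a finite set of closed points. Hence the generic fibre of $Z$ is finite. After shrinking $S$, the irreducible components of $Z\times_SZ$ are disjoint and the diagonal is a union of them. After shrinking $S$ again, $f_+\M$ is good, by \ref{good}. Lemma \ref{glue} now applies.
\end{proof}

\subsection{Proof of the theorem of the introduction}

1) The functor $E\mapsto E_R$ is exact and monoidal, and it commutes with inverse images. It is faithful because a non-zero constant sequence is not negligible.

2) By \ref{generic} and \ref{rank}, $\Dc(\Spec k)$ is the thick subcategory generated by $R$. The graded endomorphism ring of $R$ is the field $\kappa$ in degree $0$, which gives the first assertion. The second follows from \ref{allgood} and \eqref{defD}, since $\Gamma(\DD\M\otimes\NN)$ lies in $\Dc(\Spec k)$.

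3) By \ref{allgood} and \ref{coh}, $\DD$ is a duality on $\Dc(X)$. So all six functors preserve $\Dc$. By \eqref{defD} and the projection formula,
\begin{align*}
\HOM(f^+\M,\NN)&=\Gamma(f^!\DD\M\otimes\NN)=\Gamma(\DD\M\otimes f_+\NN)=\HOM(\M,f_+\NN),\\
\HOM(f_!\M,\NN)&=\Gamma(f_+\DD\M\otimes\NN)=\Gamma(\DD\M\otimes f^!\NN)=\HOM(\M,f^!\NN),\\
\HOM(\DD(\DD\M\otimes\DD\M'),\NN)&=\Gamma(\DD\M\otimes\DD\M'\otimes\NN)=\HOM(\M,\mathcal Hom(\M',\NN)).
\end{align*}

4) Relative duality is \eqref{comm}. For smooth $f$, both $f^+$ and $f^![-2d]$ are left adjoint to $f_+$. The dual of $E_R$ was computed in \ref{good}.

5) By the projection formula, $\Gamma(E_R)=\Gamma(E)\otimes R$. On every affine open of $X$, the de Rham complex of $E$ has finite-dimensional cohomology \cite{Ked3}. By the open mapping theorem for countable inductive limits of Banach spaces, it is then a perfect complex of solid $K$-modules. By Mayer--Vietoris, so is $\Gamma(E)[-2d]=R\Gamma_{\mathrm{rig}}(X,E)$, and the assertion follows.\qed

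\end{document}
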